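\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\bd}{\partial_\infty\Gamma}
\newcommand{\bdd}{\partial_\infty\Gamma^{(2)}}
\newcommand{\K}{\mathcal K}
\newcommand{\tK}{\widetilde{\mathcal K}}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\g}{\mathfrak g}
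\newcommand{\n}{\mathfrak n}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\ad}{ad}

\title[Anosov subgroups from smooth foliations]{Anosov subgroups from smooth foliations:\\ a rigidity theorem for Axiom A flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Delarue, Monclair and Sanders showed that the geodesic flow of a torsion-free Anosov subgroup is the basic set of a real analytic contact Axiom A flow with analytic foliations. We prove a converse. A torsion-free hyperbolic group is isomorphic to an Anosov subgroup as soon as some parametrization of its geodesic flow is a hyperbolic set with $C^\infty$ strong stable and unstable foliations. We assume no representation, no contact form and no regularity of the hyperbolic set, which is in general a fractal. For one-ended groups we prove an analogue of the Benoist--Foulon--Labourie theorem: every such flow is transversely homogeneous, and its temporal distance is a linear combination of logarithms of cross-ratios of Anosov representations plus a rational function.
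\end{abstract}

\maketitle

\section{Introduction}

Anosov representations were introduced by Labourie \cite{Lab06} and extended to all hyperbolic groups by Guichard and Wienhard \cite{GW12}. They are the higher rank counterpart of convex cocompact representations, and a basic problem is to decide which hyperbolic groups admit one. The usual characterizations \cite{KLP,BPS,KP} begin with a linear representation and test its singular values or eigenvalues. They do not say where the representation should come from, and some torsion-free hyperbolic groups are not linear at all \cite{CST}.

Delarue, Monclair and Sanders \cite{DMS1,DMS2} attached smooth dynamical systems to every torsion-free Anosov subgroup $\Gamma<G$. They realized Sambarino's refraction flows \cite{Sam}, which are parametrizations of the geodesic flow of $\Gamma$, as basic sets of real analytic Axiom A flows with analytic stable and unstable foliations. In the introduction to \cite{DMS2} they ask whether the existence of such structures restricts the class of groups that admit Anosov representations.

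We show that one feature of these flows, the smoothness of their foliations, is already \emph{equivalent} to the existence of an Anosov representation. The representation, and for one-ended groups a homogeneous model of the flow, can be recovered from the dynamics.

Throughout, $\Gamma$ is a torsion-free non-elementary hyperbolic group, $\bdd$ is the space of pairs of distinct points of its boundary, and ``smooth'' means $C^\infty$.

\subsection{Smooth models of the geodesic flow}

\begin{definition}\label{def:geodesic}
A \emph{geodesic flow} of $\Gamma$ is a principal $\R$-bundle $(x,y):\tK\to\bdd$, with $\R$-action $\phi^t$, together with a proper cocompact action of $\Gamma$ by bundle automorphisms covering the action on $\bdd$. We require the orbit of $p$ to run from $y(p)$ to $x(p)$: if $\gamma_t^{-1}\phi^t(p)$ stays in a compact set, then $\gamma_t\to x(p)$ as $t\to+\infty$ and $\gamma_t\to y(p)$ as $t\to-\infty$. We also call the flow on $\K=\Gamma\backslash\tK$ a geodesic flow.
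\end{definition}

The flow of Gromov and Mineyev \cite{Gr87,Min} is a geodesic flow, and so is every continuous flow orbit equivalent to it. No parametrization is preferred.

\begin{definition}
A \emph{model} of $\K$ is a smooth vector field on a manifold $\M$ together with a flow-equivariant embedding of $\K$ as a hyperbolic set. The model has \emph{smooth foliations} if near each point of $\K$ there are two smooth submersions whose fibres through the points of $\K$ are the local strong stable manifolds and the local strong unstable manifolds, respectively.
\end{definition}

The dimension of $\M$ is arbitrary, and the two foliations need not be invariant away from $\K$.

Let $x,x',y,y'\in\bd$ with $\{x,x'\}\cap\{y,y'\}=\emptyset$. In a model, one can follow strong stable and strong unstable leaves alternately through the orbits over $(x,y)$, $(x,y')$, $(x',y')$, $(x',y)$, and back to the first orbit. The resulting time shift is the \emph{temporal distance} $[x,x';y,y']$. We say that a formula holds for \emph{small quadrilaterals} if every point of $\bdd$ has a neighbourhood $C\times D$ such that it holds for $x,x'\in C$ and $y,y'\in D$.

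\subsection{Results}

\subsubsection{A dynamical characterization of Anosov groups}

\begin{introthm}\label{thm:A}
For a torsion-free non-elementary hyperbolic group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is isomorphic to an Anosov subgroup of a semisimple Lie group.
\item Some geodesic flow of $\Gamma$ is the basic set of a real analytic contact Axiom A flow with real analytic stable and unstable foliations.
\item Some geodesic flow of $\Gamma$ has a model with smooth foliations.
\end{enumerate}
\end{introthm}

The implication (1)$\Rightarrow$(2) is the theorem of Delarue--Monclair--Sanders, and (2)$\Rightarrow$(3) is immediate. We prove (3)$\Rightarrow$(1). Its most elementary consequence is that a regularity property of a flow forces a group to be linear.

\begin{introcor}
If a geodesic flow of $\Gamma$ has a model with smooth foliations, then $\Gamma$ is linear over $\R$, hence residually finite. In particular, no parametrization of the geodesic flow of the groups of \cite{CST} has such a model, in any dimension.
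\end{introcor}

\subsubsection{Homogeneity}
When $\bd$ is connected we can describe the given flow, and not only the group.

\begin{introthm}\label{thm:B}
Let $\Gamma$ be one-ended, and let $\K$ be a geodesic flow of $\Gamma$ which has a model with smooth foliations. Then there are
\begin{enumerate}
\item a finite dimensional real Lie algebra $\g$, with connected adjoint group $G$, and an action of $\Gamma$ on $\g$ by automorphisms;
\item two $\Gamma$-invariant $G$-orbits $X^\pm$ in Grassmannians of $\g$, and continuous equivariant injections $\xi^\pm:\bd\to X^\pm$;
\item an open $G$-orbit $X\subset X^+\times X^-$ containing $(\xi^+(x),\xi^-(y))$ for all $x\neq y$;
\item a closed $2$-form $\omega$ on $X$, invariant under $G$ and $\Gamma$ and vanishing on each factor, which is the pullback of the Kostant--Kirillov--Souriau form of a coadjoint orbit;
\end{enumerate}
such that for small quadrilaterals
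\[
[x,x';y,y']=\int_{\xi^+(x)}^{\xi^+(x')}\int_{\xi^-(y)}^{\xi^-(y')}\omega .
\]
\end{introthm}

For the contact flows of \cite{DMS2}, the spaces $X^\pm$ are opposite flag manifolds, $X=G/L_\Theta$ is the transverse flag space, and $\omega$ is the symplectic form attached to the additive character $\mathbf b$. As for Anosov flows, the temporal distance determines the periods up to a cohomology class (Remark \ref{rem:canonical}).

\subsubsection{The temporal distance in closed form}
A projective Anosov representation $\rho:\Gamma\to\PGL(d,\C)$ has boundary maps $\xi$ and $\xi^*$ to lines and hyperplanes, and a cross-ratio
\[
B_\rho(x,x';y,y')=\frac{\langle\xi^*(y),\xi(x)\rangle\,\langle\xi^*(y'),\xi(x')\rangle}{\langle\xi^*(y'),\xi(x)\rangle\,\langle\xi^*(y),\xi(x')\rangle}\in\C^\times .
\]

\begin{introthm}\label{thm:C}
In the situation of Theorem \ref{thm:B}, the complex Zariski closures $Z^\pm$ of $\xi^\pm(\bd)$ are rational varieties. There are finitely many projective Anosov representations $\rho_j:\Gamma\to\PGL(d_j,\C)$, constants $c_j\in\C$, and a $\Gamma$-invariant rational function $R$ on $(Z^+)^2\times(Z^-)^2$, such that for small quadrilaterals
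\[
[x,x';y,y']=\sum_j c_j\log B_{\rho_j}(x,x';y,y')+R\big(\xi^+(x),\xi^+(x');\xi^-(y),\xi^-(y')\big).
\]
\end{introthm}

The temporal distance of a refraction flow has this form with real $c_j$ and $R=0$. Section \ref{sec:examples} shows how non-real coefficients and rational terms arise, from rotation angles and from Margulis invariants. This is why we do not claim that $\g$ is reductive.

\subsection{Axiom A flows vs.\ Anosov flows}
The closest earlier result is the theorem of Benoist, Foulon and Labourie \cite{BFL}, which followed work of Ghys \cite{Ghys} and Kanai \cite{Kanai}. It states that a contact Anosov flow with smooth foliations on a closed manifold is, up to finite covers and a time change given by a closed $1$-form, the geodesic flow of a rank one locally symmetric space. Fang \cite{Fang} studied variants in which the contact form is replaced by other invariant structures. The proof in \cite{BFL} starts from an invariant connection and from Gromov's theorem \cite{Gr88}, by which a rigid structure with a dense orbit is locally homogeneous on an open dense set.

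That starting point is not available here. We assume no rigid structure, the set $\K$ usually has empty interior, and the flow has no recurrence outside $\K$. The conclusion also has to change, since \cite{DMS2} provides examples in every rank. We do borrow two ideas from these papers: exponential contraction forces invariant objects to vanish, and the hyperbolic part of a return map is a source of symmetries. Our finite determination statement (Lemma \ref{lem:reduced}) is modelled on finite jet determination in CR geometry \cite{BER}.

In a different direction, Labourie \cite{Lab07} recovered Hitchin representations from cross-ratios satisfying a finite rank condition. In Theorem \ref{thm:C} the finite dimensionality is a consequence of smoothness. Later work on the flows of \cite{DMS1,DMS2}, such as \cite{GLW,WYZ}, starts from a given linear group.

\subsection{Further questions}
Theorems \ref{thm:B} and \ref{thm:C} use the connectedness of $\bd$, and we make no claim about individual flows when $\Gamma$ has infinitely many ends. We do not determine which expressions in Theorem \ref{thm:C} are realized by flows. It would also be interesting to know whether Theorem \ref{thm:A} survives when only the weak foliations are smooth.

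\subsection{Structure of the paper and proof strategy}
After the background in Section \ref{sec:background}, we transfer the model to the boundary in Section \ref{sec:boundary}. The result is a pair of smooth structures on $\bd$ and a smooth Gromov product $\Phi(x,y)$.

Section \ref{sec:symmetries} is the core of the paper. It studies the infinitesimal symmetries of $\Phi$. A periodic orbit gives a symmetry in the sense of formal power series. Contraction spreads it along stable and unstable leaves, and Sard's theorem on the connected set $\bd$ turns it into a true symmetry. The symmetries form a finite dimensional space which acts transitively.

In Section \ref{sec:anosov} we show that $\Gamma$ acts on this space and extract an Anosov representation, proving Theorem \ref{thm:A}. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:homogeneous} and \ref{sec:formula}. Section \ref{sec:examples} contains examples.

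\section{Background}\label{sec:background}

We use the stable manifold theorem for hyperbolic sets without further comment, see \cite{FH}.

\subsection{Hyperbolic groups}
An element $\gamma\neq e$ has an attracting and a repelling fixed point $\gamma^\pm\in\bd$, and a stable length $|\gamma|_\infty>0$. The points $\gamma^+$ are dense in $\bd$. If $g_n^{-1}\to x\in\bd$, then the diameter of $g_n(C)$ tends to $0$ for every compact $C\subset\bd\setminus\{x\}$. The action on $\bd$ is minimal, which we often use in the following form:
\begin{equation}\label{eq:min}
\text{a $\Gamma$-invariant semicontinuous function $\bd\to\{0,\dots,N\}$ is constant.}
\end{equation}

\begin{fact}[\cite{BM,Bow,Swa}]\label{fact:cut}
If $\Gamma$ is one-ended, then $\bd$ is connected, locally connected and has no cut point. In particular $\bdd$ is connected.
\end{fact}

\begin{fact}[Moore, see {\cite[Ch.~IX]{Nad}}]\label{fact:moore}
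A metric continuum which is disconnected by every pair of distinct points, and is not a point, is a circle.
\end{fact}

\subsection{Anosov representations}
Write $\lambda_1\geq\lambda_2\geq\cdots$ for the logarithms of the moduli of the eigenvalues of a matrix.

\begin{fact}[{\cite[Prop.~1.2]{KP}, together with \cite{KLP,BPS}}]\label{fact:KP}
Let $d\geq2$ and $\rho:\Gamma\to\GL(d,\R)$. If there is $c>0$ with $(\lambda_1-\lambda_2)(\rho(\gamma))\geq c|\gamma|_\infty$ for all $\gamma$, then $\rho$ is projective Anosov.
\end{fact}

The same holds for $\PGL(d,\C)$, as one sees by composing with the action on Hermitian forms. A projective Anosov representation of a torsion-free group is faithful and has discrete image. Its boundary maps are injective and transverse, and $\xi$ is the unique continuous map sending each $\gamma^+$ to the attracting line of $\rho(\gamma)$ \cite{GW12}.

\begin{fact}[\cite{DGK}]\label{fact:free}
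If two groups are isomorphic to Anosov subgroups, then so is their free product.
\end{fact}

\subsection{Calculus on closed sets}\label{sec:calculus}
A \emph{smooth structure} on a second countable space $B$ is a sheaf of functions which is locally isomorphic to the sheaf of restrictions of smooth functions to a locally closed subset of some $\R^m$. The least possible $m$ near a point is the \emph{dimension} at that point. It is upper semicontinuous, and it has nothing to do with topological dimension.

Suppose that the dimension is a constant $m$, and use only charts in $\R^m$. If a smooth function on $\R^m$ vanishes on an open subset $O$ of $B$, then its differential vanishes on $O$. Otherwise a piece of $O$ would lie in a hypersurface. By induction,
\begin{equation}\label{eq:full}
\text{a smooth function vanishing on an open set $O\subset B$ is flat at every point of $O$.}
\end{equation}
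Here \emph{flat} means that all derivatives vanish. Thus smooth functions on $B$ have well-defined derivatives of all orders, and identities between them may be differentiated. Changes of chart extend to local diffeomorphisms of $\R^m$. Tangent vectors, differential forms, vector bundles and jet bundles $J^N$ are defined as on a manifold, and a bundle map of constant rank has smooth kernel and image. Property \eqref{eq:full} passes to products. If $B$ is compact, a partition of unity embeds it smoothly in a Euclidean space, and we use the induced distance.

\begin{lem}\label{lem:sard}
If $f:B\to\R$ is smooth and $df=0$, then $f(B)$ has measure zero. In particular $f$ is constant on connected subsets of $B$.
\end{lem}

\begin{proof}
In a chart, every point of $B$ is a critical point of an extension of $f$. Apply Sard's theorem in countably many charts.
\end{proof}

\section{Smooth structures on the boundary}\label{sec:boundary}

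From now on we fix a geodesic flow $\K$ and a model $\M$ with smooth foliations. Since $\Gamma$ is torsion-free, $\tK\to\K$ is a covering, and we identify small subsets of $\tK$ with subsets of $\M$. Fix a compact set $Q\subset\tK$ whose translates cover $\tK$.

\subsection{The Gromov product}

\begin{prop}\label{prop:data}
There are two $\Gamma$-invariant smooth structures of constant dimension on $\bd$, denoted by $+$ and $-$, and continuous functions $t^\pm:\tK\to\R$, with the following properties.
\begin{enumerate}
\item $t^\pm\circ\phi^s=t^\pm+s$. The strong stable leaves of $\tK$ are the fibres of $(x,t^+)$, and the strong unstable leaves are the fibres of $(y,t^-)$.
\item Give $\bdd$ the product of the structure $+$ in $x$ and the structure $-$ in $y$. Then $(x,y,t^+)$ identifies the smooth structure induced by $\M$ on $\tK$ with that of $\bdd\times\R$, and $t^+-t^-=\Phi(x,y)$ for a smooth function $\Phi$.
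\item $t^+\circ\gamma=t^++c^+(\gamma,x)$ and $t^-\circ\gamma=t^-+c^-(\gamma,y)$, where $c^\pm(\gamma,\cdot)$ is smooth for the structure $\pm$.
\end{enumerate}
\end{prop}

\begin{proof}
We first identify the weak stable leaves. Two orbits of $\tK$ that stay close in the future have the same $x$, by Definition \ref{def:geodesic}. Conversely let $p$ lie over $(x,y)$ and $q$ over $(x,y')$, and choose $g_t\in\Gamma$ with $g_t\phi^t(p)\in Q$. Since $g_t^{-1}\to x$, the points $g_ty$ and $g_ty'$ are arbitrarily close for large $t$. They are close for all $t\geq0$ if $y'$ is close to $y$. For these $t$ the orbit of $q$ passes close to $\phi^t(p)$, at a time depending continuously on $t$. By the stable manifold theorem $q$ lies on the weak stable leaf of $p$, and on the local one if $q$ is close to $p$. The same holds for $y$ and unstable leaves.

Now fix $p$. The stable submersion restricts to a local diffeomorphism on the local weak unstable manifold $W^u_{\rm loc}(p)\times(-\varepsilon,\varepsilon)$. So there is a smooth map $(u,s^+)$ from a neighbourhood of $p$ in $\M$ to this product, such that each nearby $q\in\K$ lies on the local strong stable manifold of $\phi^{s^+(q)}(u(q))$. Define $(v,s^-)$, with values in $W^s_{\rm loc}(p)\times(-\varepsilon,\varepsilon)$, in the same way. Then $(u,v,s^+)$ is a chart of $\M$ at $p$.

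By the first paragraph, $u(q)$ is the point of $\K\cap W^u_{\rm loc}(p)$ over $(x(q),y(p))$, and similarly for $v$. So in this chart $\K$ is a product $C\times D\times(-\varepsilon,\varepsilon)$, where $u$ identifies $C$ with a neighbourhood of $x(p)$ in $\bd$ and $v$ identifies $D$ with a neighbourhood of $y(p)$. This gives smooth structures near $x(p)$ and $y(p)$. The function $s^+-s^-$ is smooth and constant along orbits in $\K$, so on $\K$ it is a smooth function of $(u,v)$.

If $(u',s'^+)$ comes from a nearby point $p'$, then on $\K$ the smooth maps $u'$ and $s'^+-s^+$ depend only on $u$. They are therefore smooth functions of $u\in C$. The construction also commutes with the flow and with $\Gamma$. Any two points with the same $x$ can be moved close to each other by flowing them forward. Hence we obtain a well-defined $\Gamma$-invariant structure $+$. Its dimension is constant by \eqref{eq:min}.

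Likewise, the strong stable leaves of $\tK$ form a principal $\R$-bundle over $\bd$, with smooth transition functions and a smooth action of $\Gamma$. A partition of unity gives a smooth trivialization $t^+$, which locally differs from $s^+$ by a smooth function of $x$. The same argument gives the structure $-$ and $t^-$.
\end{proof}

We write $T^\pm$ and $d^\pm$ for the tangent bundles and distances of the two structures. The proposition gives
\begin{gather}
\Phi(\gamma x,\gamma y)=\Phi(x,y)+c^+(\gamma,x)-c^-(\gamma,y),\label{eq:cocycle}\\
[x,x';y,y']=\Phi(x,y)+\Phi(x',y')-\Phi(x,y')-\Phi(x',y).\label{eq:temporal}
\end{gather}
Reversing time exchanges $x$ with $y$ and $+$ with $-$. So every statement below has a symmetric version, which we use freely.

\subsection{Contraction}
For $p\in\tK$ over $(x,y)$, choose $g_n\in\Gamma$ with $g_n\phi^n(p)\in Q$ for $n\geq0$. The pairs $(g_nx,g_ny)$ lie in a compact subset of $\bdd$ and the elements $g_{n+1}g_n^{-1}$ lie in a finite set, both independent of $p$. An element $\gamma\neq e$ translates the orbit over $(\gamma^+,\gamma^-)$ by its period $\ell(\gamma)$. The finiteness just noted gives $|\gamma|_\infty\leq C\ell(\gamma)$ for a constant $C$.

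\begin{lem}\label{lem:contraction}
There is $c>0$ with the following properties.
\begin{enumerate}
\item For $p$ and $g_n$ as above and every $y'\neq x$, the quantities
\[
d^-(g_ny,g_ny'),\qquad \big\|dg_n|_{T^-_y}\big\|,\qquad \big\|(dg_n|_{T^+_x})^{-1}\big\|
\]
are $O(e^{-cn})$.
\item For $\gamma\neq e$ and both signs, the spectral radius of $d\gamma$ on $T^\pm_{\gamma^+}$ is at most $e^{-c|\gamma|_\infty}$, and $d^\pm(\gamma^nx,\gamma^+)$ decays exponentially for every $x\neq\gamma^-$.
\end{enumerate}
\end{lem}

\begin{proof}
The point over $(x,y')$ with the same $t^+$ as $p$ lies on the strong stable leaf of $p$, and $y$ is a smooth, hence locally Lipschitz, map on $\tK$. This gives the first estimate. Differentiating the inclusion $\K\subset\M$ with $(x,t^+)$ fixed embeds $T^-_y$ in $E^s_p$, and differentiating with $(y,t^-)$ fixed embeds $T^+_x$ in $E^u_p$. These embeddings are continuous and equivariant, which gives the other two estimates. For (2), apply (1) and its symmetric version to the periodic orbits of $\gamma^{-1}$ and $\gamma$.
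\end{proof}

\section{Infinitesimal symmetries}\label{sec:symmetries}

From here on $\Gamma$ is one-ended, except in the proof of Theorem \ref{thm:A}.

\subsection{Propagation of flatness}

\begin{lem}\label{lem:flat}
Let $\mathcal V\to(\bd,+)$ and $\mathcal W\to\bdd$ be smooth $\Gamma$-equivariant vector bundles, and let $\sigma(x,y):\mathcal V_x\to\mathcal W_{(x,y)}$ be a smooth equivariant family of linear maps. There is $N$ such that, for all $(x,y_0)\in\bdd$ and $v\in\mathcal V_x$: if the $N$-jet of $y\mapsto\sigma(x,y)v$ vanishes at $y_0$, then $\sigma(x,y)v=0$ for all $y\neq x$.
\end{lem}

\begin{proof}
Take $p$ over $(x,y_0)$ and $g_n$ as above, and fix $y\neq x$. For large $n$ the pairs $(g_nx,g_ny)$ lie in a fixed compact set. Since the $g_{n+1}g_n^{-1}$ lie in a finite set, there is $C$, depending only on the bundles, such that $|g_nv|=O(e^{Cn})$ and the map $g_n^{-1}:\mathcal W_{(g_nx,g_ny)}\to\mathcal W_{(x,y)}$ has norm $O(e^{Cn})$.

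By equivariance, the $N$-jet of $\sigma(g_nx,\cdot)g_nv$ vanishes at $g_ny_0$. Taylor's formula is uniform on compact sets, so Lemma \ref{lem:contraction} gives $|\sigma(g_nx,g_ny)g_nv|=O(e^{Cn-Ncn})$. Thus $|\sigma(x,y)v|=O(e^{(2C-Nc)n})$, and any $N>2C/c$ works.
\end{proof}

Set $E^\pm=T^\pm\oplus\R$. To $(A,a)\in E^+_x$ and $(B,b)\in E^-_y$ we attach the functions
\[
S^+(A,a):\ y\mapsto a-\partial_A\Phi(x,y),\qquad\quad S^-(B,b):\ x\mapsto b+\partial_B\Phi(x,y),
\]
defined on $\bd\setminus\{x\}$ and $\bd\setminus\{y\}$. Let $\gamma$ act on $E^+$ by
\[
\gamma(A,a)=\big(d\gamma(A),\,a+\partial_Ac^+(\gamma,x)\big),
\]
and similarly on $E^-$. By \eqref{eq:cocycle}, $S^\pm(\gamma e)=(S^\pm e)\circ\gamma^{-1}$. The rank of $S^\pm$ on a fibre is lower semicontinuous and invariant, hence constant. Locally its kernel is cut out by finitely many evaluations. So
\[
\E^\pm=E^\pm/\ker S^\pm
\]
are smooth equivariant vector bundles. They contain the constants $\R$, and $\E^\pm/\R$ is a quotient of $T^\pm$. Passing to $\E^\pm$ is what allows us to dispense with a contact form.

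\begin{lem}\label{lem:reduced}
There is $N_0$ such that for all $(x,y)\in\bdd$ the maps
\[
\E^+_x\ni e\mapsto j^{N_0}_y(S^+e),\qquad \E^-_y\ni e\mapsto j^{N_0}_x(S^-e)
\]
are injective. Moreover $\E^\pm$ have rank at least $2$.
\end{lem}

\begin{proof}
The first claim is Lemma \ref{lem:flat} for $\mathcal V=\E^+$ and $\mathcal W$ trivial.

If $\E^+$ had rank $1$, then $d_x\Phi(x,y)$ would not depend on $y$. Take $\gamma\neq e$ and put $F(x)=\Phi(x,\gamma^-)-\Phi(x,\gamma^+)$ for $x\neq\gamma^\pm$, so that $dF=0$. By \eqref{eq:cocycle},
\[
F(\gamma x)-F(x)=c^-(\gamma,\gamma^+)-c^-(\gamma,\gamma^-)=-\ell(\gamma^{-1})-\ell(\gamma)<0 .
\]
The group $\langle\gamma\rangle$ acts cocompactly on $\bd\setminus\{\gamma^\pm\}$, so $F$ extends to a continuous map $\bd\to[-\infty,+\infty]$ taking both infinite values. As $\bd$ is connected, this map is onto. This contradicts Lemma \ref{lem:sard}.
\end{proof}

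\subsection{Formal symmetries are symmetries}
For smooth local sections $Y$ of $\E^+$ and $Y'$ of $\E^-$, put
\[
F_{Y,Y'}(x,y)=\big(S^+Y(x)\big)(y)-\big(S^-Y'(y)\big)(x).
\]

\begin{definition}
A \emph{symmetry} is a function $H$ on an open subset of $\bdd$ which is locally of the form
\[
H(x,y)=\big(S^+Y(x)\big)(y)=\big(S^-Y'(y)\big)(x).
\]
We write $\G$ for the sheaf of symmetries. A pair $(Y,Y')$ is a \emph{formal symmetry} at $(x_0,y_0)$ if $F_{Y,Y'}$ is flat at that point.
\end{definition}

By Lemma \ref{lem:reduced}, a symmetry determines $Y$ and $Y'$. The constants are symmetries, and $\Gamma$ acts on $\G$. We will see in Section \ref{sec:homogeneous} that symmetries are the Hamiltonians of vector fields which commute with the flow and preserve both foliations.

\begin{lem}\label{lem:extend}
Let $(Y,Y')$ be a formal symmetry at $(x_0,y_0)$. There is a unique smooth section $Y^\sharp$ of $\E^-$ over $\bd\setminus\{x_0\}$ such that $(Y,Y^\sharp)$ is a formal symmetry at $(x_0,y)$ for every $y\neq x_0$. It depends only on the $N_0$-jet of $Y$ at $x_0$, and linearly. It has the same Taylor series as $Y'$ at $y_0$.
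\end{lem}

\begin{proof}
Let $N\geq N_0$. By Lemma \ref{lem:reduced}, the map $e\mapsto j^N_x(S^-e)$ embeds $\E^-_y$ in the space $J^N_x$ of $N$-jets of functions at $x$. The quotients $\mathcal W_{(x,y)}=J^N_x/\E^-_y$ form a smooth equivariant bundle. Let $\mathcal V=J^N\E^+$. Define $\sigma(x,y)$ by sending the jet of a section $Y$ at $x$ to the class of the jet at $x$ of the function $x'\mapsto(S^+Y(x'))(y)$.

The element $\sigma(x_0,y)\,j^N_{x_0}Y$ is the class of $j^N_{x_0}F_{Y,Y'}(\cdot,y)$ for $y$ near $y_0$, so it is flat in $y$ at $y_0$. By Lemma \ref{lem:flat} it vanishes for all $y\neq x_0$. Hence for each such $y$ there is a unique $Y^\sharp(y)\in\E^-_y$ with $j^N_{x_0}F_{Y,Y^\sharp}(\cdot,y)=0$. By uniqueness it does not depend on $N$. It is smooth in $y$, because an injective bundle map has a smooth left inverse.

All $x$-derivatives of $F_{Y,Y^\sharp}$ now vanish on $\{x_0\}\times(\bd\setminus\{x_0\})$. By \eqref{eq:full} so do their $y$-derivatives. Finally $(S^-(Y'-Y^\sharp)(y))(x)$ is flat at $(x_0,y_0)$. Applying the left inverse to its $N_0$-jet in $x$ shows that $Y'-Y^\sharp$ is flat at $y_0$.
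\end{proof}

Let $\g^+_x$ be the set of Taylor series at $x$ of sections $Y$ that belong to a formal symmetry at $(x,y)$ for some $y$, equivalently for all $y\neq x$. Define $\g^-_y$ symmetrically. Lemma \ref{lem:extend} and its symmetric version give mutually inverse linear maps
\[
\g^+_x\simeq\g^-_y\qquad\text{for all }(x,y)\in\bdd .
\]
Since they factor through $N_0$-jets, these spaces are finite dimensional. Let $\G^\pm$ be the sheaf of smooth sections of $\E^\pm$ whose Taylor series at every point lies in $\g^\pm$.

\begin{lem}\label{lem:constant}
Let $D\subset\bd$ be open and connected, and let $Y'\in\G^-(D)$. For $y\in D$, let $Y^y$ be the section of $\E^+$ over $\bd\setminus\{y\}$ obtained from the Taylor series of $Y'$ at $y$ by the symmetric version of Lemma \ref{lem:extend}. Then for $x\notin D$ the vector $Y^y(x)$ does not depend on $y\in D$.
\end{lem}

\begin{proof}
Fix $x\notin D$. Put $e(y)=Y^y(x)\in\E^+_x$ and $h(y)=(S^-Y'(y))(x)$. For each $y\in D$, the function $h-S^+e(y)$ is flat at $y$. By Lemma \ref{lem:reduced}, $e(y)$ is obtained from $j^{N_0}_yh$ by a smooth left inverse, so $e$ is smooth.

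In a chart we have, for every multi-index $\alpha$ and every $y\in D$,
\[
(\partial^\alpha h)(y)=\big(\partial^\alpha S^+e(y)\big)(y).
\]
Differentiate this identity with respect to $y_i$, and subtract the identity for the multi-index of $\partial_i\partial^\alpha$. We find $\big(\partial^\alpha S^+(\partial_ie(y))\big)(y)=0$ for all $\alpha$. So $\partial_ie(y)=0$ by Lemma \ref{lem:reduced}, and $e$ is constant by Lemma \ref{lem:sard}.
\end{proof}

\begin{prop}\label{prop:localsystem}
The sheaves $\G^\pm$ are locally constant, with finite dimensional stalks $\g^\pm_x$, and they are constant over the complement of any point. The maps $H\mapsto Y$ and $H\mapsto Y'$ identify $\G$ with the pullbacks of $\G^+$ and $\G^-$ to $\bdd$.
\end{prop}

\begin{proof}
Fix $x$. The sections $Y^\sharp$ coming from $\g^+_x$ belong to $\G^-(\bd\setminus\{x\})$, and they realize each element of $\g^-_y$ exactly once, for every $y\neq x$.

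Now let $Y'$ be a section of $\G^-$ near $y_0$, and let $D$ be a small connected neighbourhood of $y_0$. By Lemma \ref{lem:constant}, the function $F_{Y^{y_0},Y'}$ vanishes on $(\bd\setminus\overline D)\times D$. So every germ of $\G^-$ comes from a symmetry. If $Y'$ is flat at $y_0$, then $Y^{y_0}=0$, so this symmetry is zero and $Y'=0$ on $D$. Thus a germ of $\G^-$ is determined by its Taylor series, and the sections $Y^\sharp$ trivialize $\G^-$ over $\bd\setminus\{x\}$. The statements about $\G^+$ are symmetric.
\end{proof}

\subsection{Transitivity}
So far $\G$ could consist of the constants alone. For $(x,y)\in\bdd$, let $\n^+_x$ and $\n^-_y$ be the kernels of the evaluation maps from the stalk $\G_{(x,y)}$ to $\E^+_x$ and $\E^-_y$. Thus $H\in\n^+_x$ means $H(x,\cdot)=0$, and $H\in\n^-_y$ means $H(\cdot,y)=0$.

\begin{prop}\label{prop:transitive}
For every $(x,y)\in\bdd$, both evaluation maps are onto, and
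\[
\n^+_x+\n^-_y=\{H\in\G_{(x,y)}\mid H(x,y)=0\}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: a formal symmetry.} Fix $\gamma\neq e$ and charts centred at $\gamma^+$ and $\gamma^-$. Then $\gamma$ acts by pullback on the algebra $\R[[x,y]]$ of Taylor series at $(\gamma^+,\gamma^-)$, and it preserves the subalgebras $\R[[x]]$ and $\R[[y]]$.

On each finite dimensional truncation, let $\delta$ act by the scalar $s$ on the sum of the generalized eigenspaces whose eigenvalues have modulus $e^s$. These operators are compatible with the truncations. They define a derivation $\delta$, because $\gamma$ acts by algebra automorphisms. The derivation preserves $\R[[x]]$ and $\R[[y]]$, so $\delta=A+B$ for formal vector fields $A$ in $x$ and $B$ in $y$. The field $A$ vanishes at $\gamma^+$, and its linear part is invertible because $d\gamma$ has no eigenvalue of modulus $1$ on $T^+_{\gamma^+}$.

By \eqref{eq:cocycle}, the class of $\Phi$ modulo $\R[[x]]+\R[[y]]$ is fixed by $\gamma$, so it is killed by $\delta$. Hence $(A+B)\Phi=a(x)-b(y)$ for some formal series $a$ and $b$. This says that
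\[
a-\partial_A\Phi=b+\partial_B\Phi .
\]
By Borel's lemma we may realize these series by smooth sections. Then $(A,a)$ and $(B,b)$ give a formal symmetry at $(\gamma^+,\gamma^-)$.

\emph{Step 2: surjectivity.} The images of $\g^+_x\to\E^+_x$ have constant rank by \eqref{eq:min}, so they form a smooth subbundle. Let $\theta$ be a smooth section of its annihilator near $\gamma^+$. It kills the constants, so we may regard it as a $1$-form. By Proposition \ref{prop:localsystem}, the class of $(A,a)$ has the Taylor series of a section of $\G^+$. Hence $\theta(A)$ is flat at $\gamma^+$. Since $A(\gamma^+)=0$, the first derivative gives $\theta_{\gamma^+}\circ dA=0$, and so $\theta_{\gamma^+}=0$. Thus the annihilator has rank zero. The case of $\E^-$ is symmetric.

\emph{Step 3: the sum.} The spaces $\mathfrak k=\{H\mid H(x,y)=0\}$ form a smooth equivariant bundle over $\bdd$. By Step 2 there are equivariant bundle isomorphisms $\mathfrak k/\n^\pm\simeq\E^\pm/\R$, and the right side is a quotient of $T^\pm$.

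Let $\theta\in\mathfrak k^*$ vanish on $\n^+_x+\n^-_y$. Take $g_n$ as in Lemma \ref{lem:contraction} and put $\theta_n=\theta\circ g_n^{-1}$. Regarding $\theta$ as a covector on $T^+_x$ gives $|\theta_n|=O(e^{-cn})|\theta|$. Regarding it as a covector on $T^-_y$ gives $|\theta|=O(e^{-cn})|\theta_n|$. The norms involved are uniformly equivalent, because the pairs $(g_nx,g_ny)$ stay in a compact set. Hence $\theta=0$.
\end{proof}

\section{The Anosov representation}\label{sec:anosov}

\subsection{Smooth equivariant maps have eigenvalue gaps}

\begin{lem}\label{lem:gap}
Let $\gamma\neq e$, let $V$ be a finite dimensional real or complex vector space, and let $g\in\GL(V)$. Let $f:\bd\setminus\{\gamma^-\}\to\PP(V)$ be smooth for one of the two structures. Assume that its image spans $V$ and that $f\circ\gamma=g\circ f$. If $\lambda$ is the eigenvalue of $g$ on the line $f(\gamma^+)$, then all eigenvalues of $g$ on $V/f(\gamma^+)$ have modulus at most $|\lambda|e^{-c|\gamma|_\infty}$.
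\end{lem}

\begin{proof}
Near $\gamma^+$, lift $f$ to a smooth map $v$ with values in $V\setminus\{0\}$. Then $gv(x)=\lambda(x)v(\gamma x)$ with $\lambda(\gamma^+)=\lambda$. Let $\mathcal F^k\subset V^*$ be the space of $\theta$ such that all derivatives of $\theta\circ v$ of order less than $k$ vanish at $\gamma^+$. This filtration is invariant under $g$, and $\mathcal F^1$ is the dual of $V/f(\gamma^+)$.

The quotient $\mathcal F^k/\mathcal F^{k+1}$ embeds in the space of homogeneous polynomials of degree $k$ on the tangent space at $\gamma^+$. On it the transpose of $g$ acts by $P\mapsto\lambda\,P\circ d\gamma$. By Lemma \ref{lem:contraction}, its eigenvalues have modulus at most $|\lambda|e^{-kc|\gamma|_\infty}$.

It remains to see that $\mathcal F^\infty=\bigcap_k\mathcal F^k$ is zero. Let $\theta\in\mathcal F^\infty$, $x\neq\gamma^-$ and $w\in f(x)$. For large $n$ the vector $g^nw$ is a multiple of $v(\gamma^nx)$, and $\theta\circ g^{-n}\in\mathcal F^\infty$. Both have norm $O(C^n)$ for some $C$. So for every $N$,
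\[
\theta(w)=(\theta\circ g^{-n})(g^nw)=O\big(C^{2n}\,d^\pm(\gamma^nx,\gamma^+)^N\big).
\]
This tends to $0$ if $N$ is large. As the image of $f$ spans $V$, we get $\theta=0$.
\end{proof}

Let $k$ be the rank of $\E^+$. For $x\in\bd$ consider the line
\[
L_x=\Lambda^k(\n^+_x)^\perp\subset\Lambda^k(\g^+_x)^* .
\]
It determines $\n^+_x$, and it depends smoothly on $x$ in a local trivialization of $\G^+$.

\subsection{Global symmetries}

\begin{prop}\label{prop:global}
The sheaves $\G$ and $\G^\pm$ are constant.
\end{prop}

\begin{proof}
Suppose that $\bd$ is not a circle. By Fact \ref{fact:moore} there are two distinct points whose complement is connected. Each of $\G^\pm$ is constant over the complement of either point, and these two open sets have connected intersection. So $\G^\pm$, and with them $\G$, are constant.

Suppose now that $\bd$ is a circle. The two projections of the annulus $\bdd$ to $\bd$ induce the same isomorphism of fundamental groups. So the three sheaves have a common monodromy $z$, which we regard as an automorphism of each of them.

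Let $V_x$ be the span of the lines $L_{x'}$ for $x'$ in a sufficiently small neighbourhood of $x$. Its dimension is upper semicontinuous, hence constant by \eqref{eq:min}. Therefore the $V_x$ form a locally constant subsheaf, and $z$ preserves it. Let $\gamma\neq e$ preserve the orientation of the circle. Lemma \ref{lem:gap}, applied over the interval $\bd\setminus\{\gamma^-\}$, shows that $L_{\gamma^+}$ is the dominant eigenline of $\gamma$ in $V_{\gamma^+}$. Since $z$ commutes with $\gamma$, it preserves this line.

By density, $z$ preserves $\n^+_x$ for all $x$, and by symmetry it preserves $\n^-_y$ for all $y$. By Proposition \ref{prop:transitive} it preserves the hyperplane $\{H\mid H(x,y)=0\}$, and it fixes the constant $1$. Hence $(zH)(x,y)=H(x,y)$ for all $H$ and all $(x,y)$, so $z$ is the identity.
\end{proof}

Let $\g=\G(\bdd)$. This is a finite dimensional space of functions on $\bdd$ on which $\Gamma$ acts, and it maps isomorphically onto each stalk. We obtain smooth equivariant maps to Grassmannians of $\g$,
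\[
\xi^+(x)=\n^+_x,\qquad \xi^-(y)=\n^-_y .
\]

\begin{prop}\label{prop:anosov}
The representation of $\Gamma$ on the span $V\subset\Lambda^k\g^*$ of the lines $L_x$ is projective Anosov, with boundary map $x\mapsto L_x$. The maps $\xi^\pm$ are injective.
\end{prop}

\begin{proof}
Suppose that $\dim V=1$. Then $\n^+_x$ is a fixed $\Gamma$-invariant subspace $\n$. For every $x$, the representation $\g/(\n\oplus\R)$ is identified with the quotient $\E^+_x/\R$ of $T^+_x$, which is non-zero by Lemma \ref{lem:reduced}. Taking $x=\gamma^+$ shows that all eigenvalues of $\gamma$ on it have modulus less than $1$. Taking $x=\gamma^-$ shows the same for $\gamma^{-1}$. This is absurd, so $\dim V\geq2$.

Lemma \ref{lem:gap} now shows that $L_{\gamma^+}$ is the attracting line of $\gamma$ on $V$, and that $\lambda_1-\lambda_2\geq c|\gamma|_\infty$. We conclude by Fact \ref{fact:KP}. The boundary map is injective, hence so is $\xi^+$. The case of $\xi^-$ is symmetric.
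\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Assume (1). By the main theorems of \cite{DMS1,DMS2}, a refraction flow of $\Gamma$ with regular parameter is the basic set of a real analytic contact Axiom A flow with analytic foliations. This gives (2), and (2) implies (3).

Assume (3). If $\Gamma$ is one-ended, rescale the representation of Proposition \ref{prop:anosov} so that its determinant is $\pm1$. It is still projective Anosov, and it is faithful. This gives (1).

In general, the theorems of Grushko and Stallings write $\Gamma=\Gamma_1*\dots*\Gamma_r*F$, with each $\Gamma_i$ one-ended and $F$ free. Each $\Gamma_i$ is quasiconvex and malnormal. Let $\tK_i\subset\tK$ be the preimage of $\partial_\infty\Gamma_i^{(2)}$. Its translates by distinct cosets of $\Gamma_i$ are closed, pairwise disjoint and locally finite. Hence $\Gamma_i\backslash\tK_i$ embeds in $\K$ as a compact invariant subset. It is a geodesic flow of $\Gamma_i$, and $\M$ is a model of it with smooth foliations. So each $\Gamma_i$ satisfies (1). The group $\mathbb Z$ also satisfies (1), and Fact \ref{fact:free} finishes the proof.\qed

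\section{The homogeneous model}\label{sec:homogeneous}

\subsection{The Lie algebra of symmetries}
On $\tK\simeq\bdd\times\R$ consider the invariant $1$-form
\[
\tau=dt^+-d_x\Phi=dt^-+d_y\Phi,\qquad d\tau=d_xd_y\Phi .
\]
Let $H\in\g$, and choose local lifts $(A,a)$ and $(B,b)$ to $E^\pm$ of its two sections. In the coordinates $(x,y,t^+)$, put
\[
W=A(x)\partial_x+B(y)\partial_y+a(x)\partial_{t^+}.
\]
The equation $a-\partial_A\Phi=b+\partial_B\Phi$ says exactly that $Wt^-=b(y)$, and $H=\tau(W)$. Conversely, let $W$ be a vector field of this shape for which $Wt^-$ depends only on $y$. Then $\tau(W)$ is a symmetry. Such fields are closed under brackets, and they preserve $\tau$:
\[
\mathcal L_W\tau=da-d_x(W\Phi)=da-d_x(a-b)=0 .
\]
Therefore $\tau([W_1,W_2])=W_1H_2=-W_2H_1$. This function does not depend on the lifts, and we denote it by $\{H_1,H_2\}$. It makes $\g$ a Lie algebra in which the constants are central, and $\Gamma$ acts by automorphisms. Moreover
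\begin{equation}\label{eq:KKS}
d\tau(W_1,W_2)=W_1H_2-W_2H_1-\tau([W_1,W_2])=\{H_1,H_2\}.
\end{equation}
Let $G$ be the connected subgroup of $\GL(\g)$ with Lie algebra $\ad\g$. We write $H^*$ for the vector field induced by $\ad H$ on a Grassmannian of $\g$, or on a product of two of them.

\begin{lem}\label{lem:tangent}
With $H$, $A$ and $B$ as above, $d\xi^+(A(x))=-H^*(\xi^+(x))$ and $d\xi^-(B(y))=-H^*(\xi^-(y))$. Every pair in $T^+_x\oplus T^-_y$ is of the form $(A(x),B(y))$ for some $H$ and some lifts.
\end{lem}

\begin{proof}
Let $x'\mapsto H_{x'}\in\n^+_{x'}$ be a smooth local section, and let $\dot H\in\g$ be its derivative at $x$ in the direction $A(x)$. Differentiating $H_{x'}(x',y)=0$ gives $\dot H(x,y)+(\partial_AH_x)(x,y)=0$. Since $H_x(x,\cdot)=0$, we also have $\{H,H_x\}(x,y)=(\partial_AH_x)(x,y)$. So $\dot H+\{H,H_x\}\in\n^+_x$, which is the first formula. The second is symmetric.

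By Proposition \ref{prop:transitive}, $\g$ maps onto the pairs $(e,e')\in\E^+_x\times\E^-_y$ with $(S^+e)(y)=(S^-e')(x)$. Any two tangent vectors can be completed to such a pair by a choice of $a$ and $b$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Put $\xi=(\xi^+,\xi^-)$. By Lemma \ref{lem:tangent}, the image of the differential of each of the maps $\xi^+$, $\xi^-$ and $\xi$ is the tangent space to the $G$-orbit. The ranks of $d\xi^\pm$ are constant by \eqref{eq:min}, and the rank of $d\xi$ is their sum.

Let $f$ be one of these three maps. We claim that its image lies in a single orbit. Fix a point $p$ of its domain. Choose a transversal $\Sigma$ to the orbit at $f(p)$, and a complement $\mathfrak m\subset\ad\g$ to the Lie algebra of the stabilizer. Near $p$ we can write $f=\exp(v)\cdot\zeta$ with smooth maps $v$ to $\mathfrak m$ and $\zeta$ to $\Sigma$. The differential of $\zeta$ is tangent both to $\Sigma$ and to the orbit of $\zeta$. That orbit has dimension $\dim\mathfrak m$, so its tangent space is $\mathfrak m\cdot\zeta$, which is complementary to $T\Sigma$. Thus $d\zeta=0$, and $\zeta$ is constant near $p$ by Lemma \ref{lem:sard} and local connectedness. Since the domain of $f$ is connected, the claim follows. The argument also shows that $f$ is smooth as a map to the orbit, and its differential is onto.

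Call the three orbits $X^+$, $X^-$ and $X$. They are $\Gamma$-invariant because $\Gamma$ normalizes $G$. Comparing dimensions shows that $X$ is open in $X^+\times X^-$.

By Proposition \ref{prop:transitive} and homogeneity, for each $(\n^+,\n^-)\in X$ the sum $\n^++\n^-$ is a hyperplane not containing $1$. Let $\mu(\n^+,\n^-)\in\g^*$ be the linear form with this kernel and with value $1$ on the constant $1$. Then $\mu$ is an equivariant map from $X$ onto a coadjoint orbit, and $\langle\mu(\xi(x,y)),H\rangle=H(x,y)$. Pulling back the Kostant--Kirillov--Souriau form gives a closed invariant form $\omega$ on $X$, with sign chosen so that
\begin{equation}\label{eq:omega}
\omega(H_1^*,H_2^*)=\langle\mu,\{H_1,H_2\}\rangle .
\end{equation}
By \eqref{eq:KKS} and Lemma \ref{lem:tangent}, $\xi^*\omega=d_xd_y\Phi$. Since $d\xi$ is onto and respects the product structures, $\omega$ vanishes on both factors at one point, hence everywhere.

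Locally we may therefore write $\omega=d_xd_y\Psi$, where $\Psi$ is a double integral of $\omega$. The function $h=\Phi-\Psi\circ\xi$ has zero mixed derivatives on a product $C\times D$ of connected neighbourhoods. By Lemma \ref{lem:sard}, $d_xh(x,y)$ does not depend on $y\in D$. By the same lemma, $h(\cdot,y)-h(\cdot,y')$ is then constant on $C$. In view of \eqref{eq:temporal}, this is the formula of Theorem \ref{thm:B}.\qed

\begin{rem}\label{rem:canonical}
Suppose that two geodesic flows of $\Gamma$ with models have the same temporal distance on small quadrilaterals. Transport along strong leaves then defines a flat $\Gamma$-invariant connection on the difference of the two $\R$-bundles over $\bdd$. Its holonomy is a class in \v Cech cohomology $H^1(\K;\R)$, and this class gives the difference of the periods. This is the analogue of the time changes by closed $1$-forms in \cite{BFL}.
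\end{rem}

\section{The temporal distance}\label{sec:formula}

In this section $x$ and $y$ also denote points of $Z^+$ and $Z^-$.

\subsection{Rationality}

\begin{lem}\label{lem:rational}
The variety $Z^\pm$ is invariant under $G$ and $\Gamma$, and contains $X^\pm$ in its smooth locus. It has a dense Zariski open subset isomorphic to a complex affine space of dimension $\dim X^\pm$.
\end{lem}

\begin{proof}
Fix $\gamma\neq e$. Let $\mathfrak u\subset\g$ be the sum of the generalized eigenspaces of $\gamma$ whose eigenvalues have modulus less than $1$. It is a subalgebra consisting of $\ad$-nilpotent elements. The tangent space to $X^+$ at $\xi^+(\gamma^+)$ is a $\gamma$-equivariant quotient of $\g$. It is also a quotient of $T^+_{\gamma^+}$, so $\gamma$ contracts it. Hence $\mathfrak u$ maps onto it, and the unipotent group $U=\exp(\ad\mathfrak u)$ has an open orbit through $\xi^+(\gamma^+)$ in $X^+$.

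The orbit of this point under the complexification of $U$ is an affine space of dimension $\dim X^+$, like every orbit of a complex unipotent group. Its Zariski closure equals that of the connected analytic manifold $X^+$.

A homogeneous polynomial which vanishes on $\xi^+(\bd)$ is flat on $X^+$ at $\xi^+(\gamma^+)$, by \eqref{eq:full} and the surjectivity of $d\xi^+$. It therefore vanishes on $X^+$. So $Z^+$ is also the Zariski closure of $X^+$. Its singular locus is $G$-invariant and proper, so it misses $X^+$. The case of $Z^-$ is symmetric.
\end{proof}

\begin{lem}\label{lem:potential}
Let $(x_0,y_0)\in X$, and let $\Psi$ be the local potential of $\omega$ with $\Psi(\cdot,y_0)=0$ and $\Psi(x_0,\cdot)=0$. Then $d\Psi$ extends to a closed rational $1$-form on $Z^+\times Z^-$.
\end{lem}

\begin{proof}
For $H\in\g$, the function $h=\langle\mu,H\rangle$ is rational, by the definition of $\mu$. By \eqref{eq:omega} and the equivariance of $\mu$, we have $dh=\iota_{H^*}\omega$. Let $A$ be the component of $H^*$ along $X^+$. Taking the part of this identity along $X^-$ gives $d_yh=d_y(\partial_A\Psi)$, so
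\[
\partial_A\Psi(x,y)=h(x,y)-h(x,y_0).
\]
The fields $A$ are algebraic and span the tangent spaces of $X^+$. Hence $d_x\Psi$ is rational. The same holds for $d_y\Psi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Use the affine coordinates $\C^m\times\C^n$ on $Z^+\times Z^-$ given by Lemma \ref{lem:rational}. Every closed rational $1$-form on an affine space can be written as
\[
\sum_i a_i\,\frac{df_i}{f_i}+dR_0,
\]
with distinct irreducible polynomials $f_i$, residues $a_i\in\C^\times$ and a rational function $R_0$. Indeed, the first homology of the complement of the polar divisor is generated by loops around its components. After the residues are subtracted, the form has a single-valued primitive of moderate growth, which is rational. Write $d\Psi$ in this way.

Call a prime divisor of $Z^+\times Z^-$ \emph{mixed} if it dominates both factors. The mixed divisors are those defined by irreducible polynomials that depend on both $x$ and $y$, and $\Gamma$ permutes them. Since $\omega$ is invariant, $\gamma^*d\Psi-d\Psi$ is the sum of a form on $Z^+$ and a form on $Z^-$. It has no pole along a mixed divisor. So $\Gamma$ preserves the residues of $d\Psi$ along mixed divisors.

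Let $c_1,\dots,c_r$ be the distinct values of $a_i$ for mixed $f_i$. Let $P_j$ be the product of the mixed $f_i$ with residue $c_j$. Then
\begin{equation}\label{eq:decomposition}
\omega=\sum_jc_j\,d_xd_y\log P_j+d_xd_yR_0 .
\end{equation}

Fix $P=P_j$. For $\gamma\in\Gamma$, the rational function $(P\circ\gamma)/P$ has no mixed zero or pole. By unique factorization,
\begin{equation}\label{eq:semi}
P(\gamma x,\gamma y)=\alpha_\gamma(x)\,\beta_\gamma(y)\,P(x,y)
\end{equation}
with rational functions $\alpha_\gamma$ and $\beta_\gamma$. Write $P(x,y)=\sum_{i=1}^du_i(x)v_i(y)$, where the $u_i$ are linearly independent and so are the $v_i$. We have $d\geq2$ because $P$ has a mixed factor.

The two sides of \eqref{eq:semi} are two shortest expressions of the same tensor in $\C(x)\otimes\C(y)$. So there is $g\in\GL(d,\C)$ with
\[
u\circ\gamma=\alpha_\gamma\cdot gu,\qquad v\circ\gamma=\beta_\gamma\cdot{}^tg^{-1}v .
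\]
This defines a homomorphism $\rho_j:\Gamma\to\PGL(d,\C)$. The rational maps $[u]$ from $Z^+$ to $\PP(\C^d)$ and $[v]$ from $Z^-$ to the dual projective space are equivariant.

The indeterminacy loci of these maps are proper, Zariski closed and $\Gamma$-invariant. They miss $\xi^\pm(\bd)$, because these sets are Zariski dense and $\Gamma$ acts minimally on them. Thus $[u]\circ\xi^+$ and $[v]\circ\xi^-$ are smooth equivariant maps on $\bd$, and their images span. By Lemma \ref{lem:gap} and Fact \ref{fact:KP}, $\rho_j$ is projective Anosov and these maps are its boundary maps. In particular they are transverse. So $d_xd_y\log P_j$ is $\Gamma$-invariant and regular along $\xi(\bdd)$, and its double integral over a small quadrilateral is $\log B_{\rho_j}$.

By \eqref{eq:decomposition}, the form $d_xd_yR_0$ is then also $\Gamma$-invariant and regular along $\xi(\bdd)$. Its double integral is the rational function
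\[
R(x,x';y,y')=R_0(x,y)+R_0(x',y')-R_0(x,y')-R_0(x',y),
\]
which is therefore $\Gamma$-invariant and regular on small quadrilaterals. Integrating \eqref{eq:decomposition} and applying Theorem \ref{thm:B} completes the proof.\qed

\section{Examples}\label{sec:examples}

We show how the rational term and the non-real coefficients of Theorem \ref{thm:C} arise. Let $\Gamma=\pi_1(S)$ for a closed orientable hyperbolic surface $S$.

\subsection{Margulis invariants}
Let $\A=\R[\varepsilon]/(\varepsilon^2)$. An infinitesimal deformation of the Fuchsian representation is a homomorphism $\rho:\Gamma\to\PSL(2,\A)$. Let $D$ be the group of matrices $\mathrm{diag}(1+\varepsilon s,1-\varepsilon s)$, and put
\[
\M=\rho(\Gamma)\backslash\PSL(2,\A)/D .
\]
Right multiplication by $\mathrm{diag}(e^{t/2},e^{-t/2})$ defines a flow on $\M$, with generator $\mathcal X$. The manifold $\M$ is a bundle of affine planes over $T^1S$, and the flow expands one direction of the fibres and contracts the other. So there is a unique continuous invariant section $\K$, which corresponds to the neutralized section of \cite{GLM}. It is a hyperbolic set, and the cosets of the two unipotent subgroups of $\PSL(2,\A)$ give smooth foliations.

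Write the diagonal part of the Maurer--Cartan form as $\tau_0+\varepsilon\tau_1$, normalized so that $\tau_0(\mathcal X)=1$. The form $\tau_0$ descends to $\M$. The form $\tau_1$ is a connection on a principal $\R$-bundle over $\M$, and pulling it back by a global section gives a $1$-form $\eta$ on $\M$. Up to a constant factor, $d\tau_0+\varepsilon\,d\eta$ is the pullback of the form $d_xd_y\log(x-y)$ on pairs of points of $\PP^1(\A)$.

For small $\delta$, consider the vector field $\mathcal X/(1+\delta\eta(\mathcal X))$ near $\K$. It preserves $\tau_0+\delta\eta$, and this form is closed on the weak leaves. The kernel of its restriction to the weak leaves therefore defines smooth foliations, which are the strong foliations of the new flow along $\K$. Let $B+\varepsilon\dot B$ be the cross-ratio of the boundary map to $\PP^1(\A)$. The new temporal distance is a constant multiple of
\[
\log B+\delta\,\dot B/B,
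\]
and the second term is a rational function of four points of $\PP^1(\A)$. The periods are $\ell(\gamma)+\delta\dot\ell(\gamma)$, where the derivative $\dot\ell$ of the length is, up to normalization, the Margulis invariant.

\subsection{Rotation angles}
Replace $\A$ by $\C$ and $D$ by the diagonal circle, and let $\rho$ be a small quasi-Fuchsian deformation of a Fuchsian representation. Then $\M$ is the unit tangent bundle of a hyperbolic $3$-manifold, and $\K$ is its trapped set. The circle bundle is trivial near $\K$: in the Fuchsian case the normal direction to the surface trivializes it, and triviality persists under small deformations. The same time change gives a model with smooth foliations. Its temporal distance is a constant multiple of $\mathrm{Re}\big((1-i\delta)\log B_\rho\big)$.

\end{document}
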